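\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ind}{\mathbb{I}}
\newcommand{\clM}{\mathcal{M}}
\newcommand{\Var}{\operatorname{Var}}

\title{Pointwise convergence in $L^1$ for Markov operators\\ with a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Suppose $P$ is a Markov operator that preserves a probability measure and has
a spectral gap in $L^2$. Its iterates $P^nf$ are known to converge almost
everywhere when $f\in L^p$ for some $p>1$. We prove that they converge for
every $f\in L^1$, and we establish a weak type $(1,1)$ maximal inequality
whose constant has the optimal dependence on the gap. In particular, this
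settles the $L^1$ problem for convolution powers with a spectral gap on the
circle and on all other compact groups. The inequality remains true for the
$q$-variation for every $q>1$, while for $q=1$ the sharp integrability
condition is $L\log\log L$. The main tool is a decomposition obtained by
truncating the function afresh at each step, which allows the $L^2$
contraction to be applied only to bounded pieces. As applications, we obtain
optimal almost everywhere rates in $L(\log L)^\alpha$, an $L^1$ ergodic
theorem for random walks on Kazhdan groups, and almost uniform convergence in
noncommutative $L^1$.
\end{abstract}

\section{Introduction}

\subsection{Iterates of Markov operators}

Let $(X,m)$ be a probability space. A {\em Markov operator} on $(X,m)$ is a
positive linear map $P:L^1\to L^1$ with $P1=1$ and $\int Pf\,dm=\int f\,dm$.
It is a contraction of every $L^p$. Hopf's ergodic
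theorem~\cite{hopf,krengel} states that, for every $f\in L^1$,
$$
\frac1n\sum_{k=0}^{n-1}P^kf\to Ef\quad\mbox{a.e.\ and in }L^1,
$$
where $E$ is the conditional expectation given the invariant sets. When $P$
is ergodic, $Ef=\int f\,dm$.

The convergence of the iterates themselves,
\begin{equation}\label{eq:ae}
P^nf\to Ef\quad\mbox{a.e.},
\end{equation}
is more delicate. Stein~\cite{stein} and Rota~\cite{rota}
proved~\eqref{eq:ae} for $f\in L^p$, $p>1$, when $P$ is the square of a
self-adjoint Markov operator. The examples of Burkholder~\cite{burkholder}
and Ornstein~\cite{ornstein} show that such results can fail for $p=1$.
Ornstein's construction was adapted by Tao~\cite{tao} to spherical averages
on free groups, and by Bowen and Burton~\cite{bowen-burton} to ball averages
on $\mathrm{PSL}_2(\mathbb R)$. The latter authors also asked whether, in
their setting, a spectral gap would restore convergence in $L^1$.

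Positive results for $p=1$ have relied on additional structure. For instance,
convergence for convolution powers on $\mathbb Z$ was obtained under moment
conditions by Reinhold-Larsson~\cite{reinhold} and by Bellow and
Calder\'on~\cite{bellow-calderon}.

\subsection{The $L^1$ problem under a spectral gap}

We say that $P$ has a {\em spectral gap} if
$$
\rho_n:=\|P^n-E\|_{L^2\to L^2}\to0 .
$$
The decay is then exponential, so that
\begin{equation}\label{eq:kappa}
\kappa:=\sum_{n\geq0}\rho_n<\infty .
\end{equation}
We exclude the trivial case where $P$ is the identity, so $\kappa\geq1$. If
$\rho_1<1$, then $\kappa\leq1/(1-\rho_1)$. For an ergodic Markov chain, a
spectral gap is the same as $\rho$-mixing; see M.~Rosenblatt's
book~\cite{mrosenblatt}.

The basic example is $Pf=\mu*f$, where $\mu$ is a probability measure on the
circle $\mathbb T$ such that
\begin{equation}\label{eq:circle}
\sup_{k\neq0}|\widehat\mu(k)|<1 .
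\end{equation}
Under a spectral gap, interpolation shows that $\|P^n-E\|_{L^p\to L^p}$ is
summable for $1<p<\infty$, and~\eqref{eq:ae} follows at once for $f\in L^p$.
Yano's extrapolation theorem~\cite{yano} extends this to $L\log L$. What
remains is the following question.

\begin{quote}
{\em If $P$ has a spectral gap, does~\eqref{eq:ae} hold for every
$f\in L^1$?}
\end{quote}

The problem goes back to the work of J.~Rosenblatt~\cite{jrosenblatt} on
compact groups; see also Jones, Rosenblatt and Tempelman~\cite{jrt}. On
compact abelian groups, Conze and Lin~\cite{conze-lin} gave a complete
criterion for~\eqref{eq:ae} in the range $p>1$. Cohen and Lin
studied~\eqref{eq:ae} for quasi-compact and hyperbounded operators
in~\cite{cohen-lin}, and recently for convolutions
satisfying~\eqref{eq:circle} in~\cite{cohen-lin2}. Their general results are
again for $p>1$. The case $p=1$ is obtained in~\cite{cohen-lin} when $P$ is
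ergodic, aperiodic and maps $L^1$ into some $L^q$ with $q>1$, which forces
$\|P^n-E\|_{L^1\to L^1}\to0$. To our knowledge, the question has remained
open even for~\eqref{eq:circle}.

There are two obstacles. First, a spectral gap gives no decay in the operator
norm of $L^1$: if all convolution powers of $\mu$ are singular, then
$\|P^n-E\|_{L^1\to L^1}=2$ for all $n$. Second, norm estimates alone cannot
give a positive answer. There are Markov operators $A_n$ that converge to the
mean exponentially fast in the operator norm of $L^2$, and an $f\in L^1$,
such that $\sup_nA_nf=\infty$ a.e.; see Proposition~\ref{prop:family}.

\subsection{Main results: Convergence, variation and rates}

Our first result, proved in Section~\ref{sec:proofs}, answers the question in
the affirmative. No self-adjointness, ergodicity or absolute continuity is
assumed.

\begin{theorem}[Pointwise convergence in $L^1$]\label{thm:main}
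Let $P$ be a Markov operator with a spectral gap, and let $\kappa$ be as
in~\eqref{eq:kappa}. Then $P^nf\to Ef$ a.e.\ for every $f\in L^1$. Moreover,
for all $\lambda>0$,
\begin{equation}\label{eq:weak}
m\Big\{\sup_{n\geq0}|P^nf|>\lambda\Big\}\leq\frac{6\kappa}{\lambda}\|f\|_1 .
\end{equation}
\end{theorem}

The dependence on $\kappa$ is optimal, already on the circle. For example,
take $\mu=(1-p)\delta_a+pm$ with $a$ irrational and $0<p\leq1/2$, so that
$\kappa=1/p$. Let $f$ be the indicator of an arc $I$ so short that the arcs
$I+na$, $0\leq n\leq\kappa$, are disjoint. On the $n$th arc we have
$P^nf\geq(1-p)^n\geq1/4$. Hence the constant in~\eqref{eq:weak} must be at
least $\kappa/4$.

We record three consequences. In the first two, $\mu^n$ denotes the $n$th
convolution power of $\mu$.

\begin{corollary}\label{cor:examples}
\mbox{}
\begin{itemize}
\item[$(i)$] Let $G$ be a compact group with Haar probability measure $m$,
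and let $\mu$ be a probability measure whose convolution operator has
spectral radius less than $1$ on the mean-zero functions in $L^2(G)$. Then
$\mu^n*f\to\int f\,dm$ a.e.\ for every $f\in L^1(G)$.
\item[$(ii)$] Let $\Gamma$ be a countable group with Kazhdan's property~(T),
and let $\mu$ be a probability measure on $\Gamma$ with support $S$ such that
$S^{-1}S$ generates $\Gamma$. Then, for every measure preserving action of
$\Gamma$ on $(X,m)$ and every $f\in L^1$, the averages
$\sum_g\mu^n(g)f(g^{-1}x)$ converge a.e.\ to the conditional expectation of
$f$ given the $\Gamma$-invariant sets.
\item[$(iii)$] Let $P$ be a Markov operator that maps $L^p$ into $L^q$ for
some $1<p<q$. Then there is an integer $d\geq1$ such that $P^{nd}f$ converges
a.e.\ for every $f\in L^1$.
\end{itemize}
\end{corollary}

Part~$(i)$ covers every measure satisfying~\eqref{eq:circle}, and hence every
probability measure on $\mathbb T$ whose Fourier coefficients tend to zero.
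It also covers the finitely supported measures on compact simple Lie groups
for which Bourgain and Gamburd~\cite{bourgain-gamburd} and Benoist and
de~Saxc\'e~\cite{benoist-saxce} established a spectral gap.

Next we measure how much the iterates oscillate. For $q\geq1$, the
$q$-variation of a sequence $(a_n)$ is
$$
V_q(a):=\sup_{n_0<n_1<\cdots}\Big(\sum_{i}|a_{n_{i+1}}-a_{n_i}|^q\Big)^{1/q},
$$
and we write $V_qf(x)$ for the $q$-variation of $(P^nf(x))_{n\geq0}$. Without
a spectral gap, variational inequalities for iterates are known for $q>2$;
see Jones and Reinhold~\cite{jones-reinhold}, and Le~Merdy and
Xu~\cite{lemerdy-xu}. With a gap, the weak type inequality holds for every
$q>1$.

\begin{theorem}[Variation of the iterates]\label{thm:variation}
Let $P$ be a Markov operator with a spectral gap.
\begin{itemize}
\item[$(i)$] There is an absolute constant $C$ such that, for $1<q\leq2$,
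$f\in L^1$ and $\lambda>0$,
$$
m\{V_qf>\lambda\}\leq\frac{C\kappa}{(q-1)\lambda}\|f\|_1 .
$$
\item[$(ii)$] If $\int|f|\log\log(e+|f|)\,dm<\infty$, then $V_1f<\infty$ a.e.
\end{itemize}
\end{theorem}

Proposition~\ref{prop:loglog} shows that the condition in~$(ii)$ is sharp. On
compact abelian groups, the range $q<2$ in~$(i)$ characterizes the spectral
gap.

\begin{theorem}[A pointwise characterization of the gap]\label{thm:converse}
Let $G$ be a compact metrizable abelian group, and let $Pf=\mu*f$, where
$\mu$ is a probability measure with $|\widehat\mu(\chi)|<1$ for every
nontrivial character $\chi$. Let $1<q<2$.
\begin{itemize}
\item[$(i)$] If $\sup_{\chi\neq1}|\widehat\mu(\chi)|<1$, then $V_qf<\infty$
a.e.\ for every $f\in L^1(G)$.
\item[$(ii)$] Otherwise, there is an $f\in L^2(G)$ with $V_qf=\infty$ a.e.
\end{itemize}
\end{theorem}

For functions that are slightly better than integrable, \eqref{eq:weak} also
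yields a rate of convergence, which is optimal by
Proposition~\ref{prop:rate}.

\begin{corollary}[Almost everywhere rates]\label{cor:rates}
Let $P$ be a Markov operator with a spectral gap and let $\alpha>0$. If
$\int|f|\log^\alpha(e+|f|)\,dm<\infty$, then
$P^nf-Ef=o(n^{-\alpha})$ a.e.
\end{corollary}

All the positive results rest on Proposition~\ref{prop:key}. At each step we
remove the part of the current function that lies below a fixed height
$\theta$, and we apply $P$ to what is left. The removed pieces are bounded
and their total mass is at most $\|f\|_1$, so the gap controls their further
evolution. Whatever is left lies above a removed piece of full height, so it
is confined, for all times together, to a set of measure at most
$\|f\|_1/\theta$. This is a variant of the filling scheme of Chacon and
Ornstein~\cite{chacon-ornstein}, in which the hole to be filled is restored
at each step. It is used in the same way as the Calder\'on--Zygmund
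decomposition.

Finally, the decomposition needs only positivity and functional calculus. In
Section~\ref{sec:nc} we use it to prove almost uniform convergence in
noncommutative $L^1$.

\section{Maximal and variational inequalities}

\subsection{Preliminaries}

Throughout this section $P$ is a Markov operator with a spectral gap, and $C$
denotes an absolute constant that may change from line to line. We have
$PE=EP=E^2=E$, and therefore
$$
(P^n-E)(P^k-E)=P^{n+k}-E,\qquad n,k\geq0 .
$$
Thus $\rho_{n+k}\leq\rho_n\rho_k$. Also $\rho_n\leq1$, so $(\rho_n)$ is
non-increasing. Since $L^2$ is dense in $L^1$, we have
$\|P^nf-Ef\|_1\to0$ for every $f\in L^1$.

For $1<q\leq2$ we write
$$
\kappa_q:=\sum_{n\geq0}\|P^n-E\|_{L^q\to L^q},
$$
so that $\kappa_2=\kappa$. The following standard estimates make the
interpolation argument of~\cite{mrosenblatt} quantitative.

\begin{lemma}\label{lem:norms}
For all $n\geq0$ and $1<q\leq2$,
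$$
\rho_n\leq2\cdot2^{-n/(2\kappa)},\qquad
\sum_{l\geq n}\rho_l\leq\kappa\rho_n,\qquad
\kappa_q\leq\frac{8\kappa}{q-1}.
$$
\end{lemma}

\noindent{\sc Proof.}
Let $N=\lfloor2\kappa\rfloor$. By monotonicity $(N+1)\rho_N\leq\kappa$, so
$\rho_N\leq1/2$. Submultiplicativity gives
$\rho_n\leq2^{-\lfloor n/N\rfloor}$, which implies the first bound, and it
also gives the second.

Put $s=2-2/q$, so that $q-1\leq s\leq1$. Since
$\|P^n-E\|_{L^1\to L^1}\leq2$, the Riesz--Thorin theorem gives
$\|P^n-E\|_{L^q\to L^q}\leq2\rho_n^s$. Using $1-2^{-s}\geq s/2$, we obtain
$\kappa_q\leq2N/(1-2^{-s})\leq8\kappa/s$.
\qed

\medskip

We now come to the key decomposition. Given $0\leq f\in L^1$ and $\theta>0$,
set $r_0:=f$ and define recursively
\begin{equation}\label{eq:scheme}
g_n:=\min\{r_n,\theta\},\qquad h_n:=r_n-g_n,\qquad r_{n+1}:=Ph_n .
\end{equation}
All of these functions are nonnegative and integrable. We also put
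$$
B_n:=\{h_n>0\},\qquad B:=\bigcup_{n\geq0}B_n,\qquad
w_n:=\sum_{k=0}^n(P^{n-k}-E)g_k .
$$

\begin{proposition}\label{prop:key}
For every $n\geq0$,
\begin{equation}\label{eq:decomp}
P^nf=h_n+(Ef-Eh_n)+w_n .
\end{equation}
Moreover:
\begin{itemize}
\item[$(a)$] $\sum_n\|g_n\|_1\leq\|f\|_1$ and
$\sum_nm(B_n)\leq\|f\|_1/\theta$.
\item[$(b)$] $0\leq Eh_n\leq Ef$, and $Eh_n$ decreases to $0$ a.e.
\item[$(c)$] For $1<q\leq2$,
$$
\sum_{n\geq0}\|w_n\|_q^q\leq\kappa_q^q\,\theta^{q-1}\|f\|_1 .
$$
\end{itemize}
\end{proposition}

\noindent{\sc Proof.}
We have $f=h_0+g_0$ and $Ph_n=h_{n+1}+g_{n+1}$. By induction,
\begin{equation}\label{eq:duhamel}
P^nf=h_n+\sum_{k=0}^nP^{n-k}g_k .
\end{equation}
Applying $E$ gives
\begin{equation}\label{eq:mass}
Ef=Eh_n+\sum_{k=0}^nEg_k ,
\end{equation}
and~\eqref{eq:decomp} follows by subtracting~\eqref{eq:mass}
from~\eqref{eq:duhamel}.

Integrating~\eqref{eq:mass} gives the first bound in~$(a)$. On $B_n$ we have
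$g_n=\theta$, so $m(B_n)\leq\|g_n\|_1/\theta$, which gives the second.

By~\eqref{eq:mass}, the sequence $Eh_n$ is non-increasing and lies between
$0$ and $Ef$. By~\eqref{eq:duhamel} we have $h_n\leq P^nf$, and hence
$$
\int Eh_n\,dm=\int h_n\,dm\leq\int_{B_n}P^nf\,dm
\leq\|P^nf-Ef\|_1+\int_{B_n}Ef\,dm .
$$
The right-hand side tends to zero because $m(B_n)\to0$. This proves~$(b)$.

Finally,
$$
\|w_n\|_q\leq\sum_{k=0}^n\|P^{n-k}-E\|_{L^q\to L^q}\|g_k\|_q ,
$$
so Young's inequality for the convolution of sequences gives
$\sum_n\|w_n\|_q^q\leq\kappa_q^q\sum_k\|g_k\|_q^q$. Since
$0\leq g_k\leq\theta$, we have $\|g_k\|_q^q\leq\theta^{q-1}\|g_k\|_1$,
and~$(c)$ follows from~$(a)$.
\qed

\subsection{Proofs}\label{sec:proofs}

\noindent{\sc Proof of Theorem~\ref{thm:main}.}
By linearity, and since $|P^nf|\leq P^n|f|$, we may assume $f\geq0$.

First apply Proposition~\ref{prop:key} with $\theta=1$. By~$(a)$ and the
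Borel--Cantelli lemma, for almost every $x$ we have $h_n(x)=0$ for all large
$n$. By~$(b)$, $Eh_n\to0$ a.e. By~$(c)$ with $q=2$, the series
$\sum_nw_n^2$ converges a.e., so $w_n\to0$ a.e. Thus~\eqref{eq:decomp} gives
$P^nf\to Ef$ a.e.

For the maximal inequality, let $\theta>0$ be arbitrary. Outside $B$ we have
$P^nf\leq Ef+w_n$ for all $n$. Therefore,
\begin{align*}
m\Big\{\sup_nP^nf>\lambda\Big\}
&\leq m(B)+m\Big\{Ef>\frac\lambda2\Big\}
+m\Big\{\sum_nw_n^2>\frac{\lambda^2}{4}\Big\}\\
&\leq\Big(\frac1\theta+\frac2\lambda
+\frac{4\kappa^2\theta}{\lambda^2}\Big)\|f\|_1 .
\end{align*}
For $\theta=\lambda/(2\kappa)$ the right-hand side equals
$(4\kappa+2)\|f\|_1/\lambda$, and~\eqref{eq:weak} follows since
$\kappa\geq1$.
\qed

\medskip

\noindent{\sc Proof of Corollary~\ref{cor:examples}.}
Part~$(i)$ is a special case of Theorem~\ref{thm:main}.

For~$(ii)$, let $\pi$ be the representation of $\Gamma$ on the orthogonal
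complement of the invariant functions in $L^2$. It suffices to show that
$\pi(\mu)=\sum_s\mu(s)\pi(s)$ has norm less than $1$. For a unit vector $v$,
$$
1-\|\pi(\mu)v\|^2=\frac12\sum_{s,t\in S}\mu(s)\mu(t)\|v-\pi(s^{-1}t)v\|^2 .
$$
If the norm were $1$, there would be a sequence of unit vectors that is
asymptotically invariant under each element of $S^{-1}S$, and hence under
each element of $\Gamma$. As $\pi$ has no nonzero invariant vector, this
contradicts property~(T).

For~$(iii)$, it is shown in~\cite{cohen-lin}, using a theorem of
Gl\"uck~\cite{gluck}, that for such a $P$ there is a $d\geq1$ for which
$P^{nd}$ converges in the operator norm of $L^2$. So Theorem~\ref{thm:main}
applies to $P^d$.
\qed

\medskip

\noindent{\sc Proof of Theorem~\ref{thm:variation}.}
Since $V_q$ is a seminorm, we may assume $f\geq0$.

For~$(i)$, note that the middle term in~\eqref{eq:decomp} is monotone in $n$
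and lies between $0$ and $Ef$. Hence, outside $B$,
$$
V_qf\leq Ef+2\Big(\sum_n|w_n|^q\Big)^{1/q}.
$$
By Proposition~\ref{prop:key} and Markov's inequality,
$$
m\{V_qf>\lambda\}\leq\Big(\frac1\theta+\frac2\lambda
+\Big(\frac{4\kappa_q}{\lambda}\Big)^q\theta^{q-1}\Big)\|f\|_1 .
$$
For $\theta=\lambda/(4\kappa_q)$ this equals
$(8\kappa_q+2)\|f\|_1/\lambda$, and Lemma~\ref{lem:norms} gives the claim.

For~$(ii)$, write $f=\sum_{j\geq0}f_j$, where $f_0=f\,\ind_{\{f\leq1\}}$ and
$f_j=f\,\ind_{\{2^{j-1}<f\leq2^j\}}$ for $j\geq1$. The hypothesis says that
\begin{equation}\label{eq:hyp}
\sum_j\|f_j\|_1\log(j+2)<\infty .
\end{equation}
Let $N_j=\lceil4\kappa j\rceil$. Since $\|f_j\|_2\leq2^j$,
Lemma~\ref{lem:norms} gives
\begin{equation}\label{eq:late}
\sum_{n\geq N_j}\|P^nf_j-Ef_j\|_1\leq2^j\kappa\rho_{N_j}\leq2\kappa\,2^{-j}.
\end{equation}
In particular, $V_1f_j<\infty$ a.e.\ for each $j$.

For the earlier times we apply Proposition~\ref{prop:key} to $f_j$ with
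$\theta=1$, and we denote the resulting objects by $g_k^{(j)}$, $w_n^{(j)}$
and $B^{(j)}$. Suppose $0\leq g\leq1$ and $a=\|g\|_1>0$. Then
$$
\|(P^l-E)g\|_1\leq\min\{2a,\rho_l\sqrt a\}.
$$
For $l_0=\lceil\kappa\log_2(1/a)\rceil$ we have $\rho_{l_0}\leq2\sqrt a$.
Splitting the sum at $l_0$ we get, for any $0<\eta\leq1$,
$$
\sum_{l\geq0}\|(P^l-E)g\|_1\leq2al_0+2\kappa a\leq C\kappa\,a\log\frac ea
\leq C\kappa\Big(a\log\frac e\eta+\eta\Big),
$$
where the last step uses $a\log(\eta/a)\leq\eta$. We apply this to
$g_0^{(j)},\ldots,g_{N_j}^{(j)}$ with $\eta=(N_j+1)^{-3}$. Together with
Proposition~\ref{prop:key}$(a)$, it gives
\begin{equation}\label{eq:early}
\sum_{n\leq N_j}\|w_n^{(j)}\|_1\leq
C\kappa\Big(\|f_j\|_1\big(1+3\log(N_j+1)\big)+(N_j+1)^{-2}\Big).
\end{equation}
Outside $B^{(j)}$ we have $V_1f_j\leq R_j$, where
$$
R_j:=Ef_j+2\sum_{n\leq N_j}|w_n^{(j)}|+2\sum_{n\geq N_j}|P^nf_j-Ef_j| .
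$$
By~\eqref{eq:hyp}, \eqref{eq:late} and~\eqref{eq:early}, we have
$\sum_j\|R_j\|_1<\infty$. Also $\sum_jm(B^{(j)})\leq\|f\|_1$, so almost every
point belongs to only finitely many of the sets $B^{(j)}$. It follows that
$V_1f\leq\sum_jV_1f_j<\infty$ a.e.
\qed

\medskip

\noindent{\sc Proof of Corollary~\ref{cor:rates}.}
Assume $f\geq0$, and for $i\geq0$ let
$F_i=f\,\ind_{\{2^i<\log_2f\leq2^{i+1}\}}$. Then
$\sum_i2^{i\alpha}\|F_i\|_1<\infty$, so there are positive numbers
$\delta_i\downarrow0$ with $\sum_i2^{i\alpha}\|F_i\|_1/\delta_i<\infty$.
By~\eqref{eq:weak} and the Borel--Cantelli lemma, at almost every point,
\begin{equation}\label{eq:high}
EF_i\leq\sup_nP^nF_i\leq\delta_i2^{-i\alpha}\qquad\mbox{for all large }i .
\end{equation}
For $n\geq4\kappa$, let $i(n)$ be the largest $i$ with $2^i\leq n/(4\kappa)$,
and write
$$
f=L_n+\sum_{i\geq i(n)}F_i,\qquad 0\leq L_n\leq2^{n/(4\kappa)} .
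$$
By~\eqref{eq:high}, the sum contributes $o(n^{-\alpha})$ to $P^nf-Ef$ a.e. By
Lemma~\ref{lem:norms}, $\|(P^n-E)L_n\|_2\leq2\cdot2^{-n/(4\kappa)}$. Hence
$\sum_nn^\alpha|(P^n-E)L_n|<\infty$ a.e., which completes the proof.
\qed

\section{Optimality}

\subsection{Compact abelian groups without a gap}

\noindent{\sc Proof of Theorem~\ref{thm:converse}.}
Part~$(i)$ follows from Parseval's identity and
Theorem~\ref{thm:variation}.

For~$(ii)$, recall that each character $\chi$ is an eigenfunction of $P$ with
eigenvalue $\widehat\mu(\chi)$. Put $n_0=0$. Since the supremum of
$|\widehat\mu(\chi)|$ over $\chi\neq1$ equals $1$ and is not attained, we can
choose inductively nontrivial characters $\chi_k$ and integers
$n_k>n_{k-1}$ such that $z_k=\widehat\mu(\chi_k)$ satisfies
$$
|z_k|^{n_{k-1}}\geq\frac34\qquad\mbox{and}\qquad|z_k|^{n_k}\leq\frac14 .
$$
These characters are necessarily distinct. Let $a_k=k^{-1/q}$, let
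$(\varepsilon_k)$ be independent uniform signs, and set
$$
f_\varepsilon=\sum_{k\geq1}\varepsilon_ka_k\chi_k\in L^2(G),\qquad
u_n(x)=\sum_{k\geq1}\varepsilon_ka_kz_k^n\chi_k(x).
$$
For each $x$ and $n$, the second series converges almost surely because
$\sum a_k^2<\infty$. By Fubini's theorem, for almost every $\varepsilon$ we
have $u_n=P^nf_\varepsilon$ a.e.\ for all $n$. It therefore suffices to prove
that, for each fixed $x$, the sequence $(u_n(x))$ has infinite $q$-variation
almost surely.

Each sequence $(z_k^n)_n$ has finite $1$-variation, so finiteness of the
$q$-variation is a tail event. Suppose it has probability one, and let
$\Delta_k=u_{n_{k-1}}(x)-u_{n_k}(x)$. Then there are a constant $M$ and an
event $A$ with $\mathbb P(A)\geq3/4$ on which $\sum_k|\Delta_k|^q\leq M$. The
coefficient of $\varepsilon_k$ in $\Delta_k$ has modulus at least $a_k/2$.
Conditioning on the other signs gives
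$\mathbb P(|\Delta_k|\geq a_k/2)\geq1/2$. Hence
$$
M\geq\sum_k\mathbb E\big[\ind_A|\Delta_k|^q\big]
\geq\frac14\sum_k\Big(\frac{a_k}{2}\Big)^q=\infty,
$$
a contradiction. The zero-one law completes the proof.
\qed

\subsection{Three examples}

The remaining examples are built from a single operator. On
$\mathbb Z_+=\{0,1,\ldots\}$ with the measure $\nu(\{k\})=2^{-k-1}$, let
$$
Qf(k):=\tfrac12f(k+1)+\tfrac12f(0).
$$
This is a Markov operator, and
$$
\Var_\nu(Qf)\leq\frac14\sum_{k\geq0}2^{-k-1}\Big|f(k+1)-\int f\,d\nu\Big|^2
\leq\frac12\Var_\nu(f).
$$
So $Q$ has norm at most $2^{-1/2}$ on mean-zero functions. The probability
densities $e_N:=2^{N+1}\ind_{\{N\}}$ satisfy
\begin{equation}\label{eq:spike}
Q^ne_N=e_{N-n}\quad(n\leq N),\qquad\qquad Q^ne_N=1\quad(n>N).
\end{equation}
Let $(X_*,m_*)$ be the product of countably many copies of
$(\mathbb Z_+,\nu)$, with coordinates $x_1,x_2,\ldots$, and let $P_*$ act as
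$Q$ in every coordinate. By the orthogonal decomposition of a product $L^2$
space, $P_*$ also has norm at most $2^{-1/2}$ on mean-zero functions.

\begin{proposition}\label{prop:loglog}
Let $\varphi:[0,\infty)\to[0,\infty)$ be non-decreasing, with
$\varphi(t)=o(\log\log t)$ as $t\to\infty$. There is an integrable $f\geq0$
on $X_*$ such that $\int f\varphi(f)\,dm_*<\infty$ and
$\sum_n|P_*^{n+1}f-P_*^nf|=\infty$ a.e.
\end{proposition}

\noindent{\sc Proof.}
Let $\beta_j=1+\varphi(2^{j^2+2})$, so that $\beta_j=o(\log j)$. Choose
disjoint finite sets $J_1,J_2,\ldots$ of integers $j\geq2$, such that
$\beta_j\leq2^{-r}\log j$ on $J_r$ and $\sum_{j\in J_r}j^{-1}\log j\geq1$. On
$J_r$, let $b_j$ be the constant multiple of $1/j$ for which
$\sum_{j\in J_r}b_j\log j=1$, and let $b_j=0$ outside these sets. Then
$$
0\leq b_j\leq\frac1j,\qquad\sum_jb_j\beta_j\leq1,\qquad
\sum_jb_j\log j=\infty .
$$
Define $f(x)=\sum_jb_je_{j^2}(x_j)$. Almost surely $x_j=j^2$ for only
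finitely many $j$. On the event that $j$ is the largest such index we have
$f\leq2^{j^2+2}$, and by independence the integral of $f$ over this event is
at most $b_j+2^{-j^2-1}$. Thus
$$
\int f\varphi(f)\,dm_*\leq\sum_j\beta_j\big(b_j+2^{-j^2-1}\big)<\infty .
$$

On the other hand, by~\eqref{eq:spike},
$$
P_*^nf(x)=\sum_{j:\,j^2<n}b_j+\sum_{j:\,j^2-x_j=n}b_j2^{x_j+1}.
$$
The first sum is bounded and monotone in $n$. Almost surely $x_j<j$ for all
large $j$, so the times $j^2-x_j$ are eventually distinct and non-adjacent.
It therefore suffices to show that $\sum_jb_j2^{x_j+1}=\infty$ a.e. The terms
of this series are independent and nonnegative, and $b_j\leq1/j$ gives
$$
\int\min\big\{1,b_j2^{x_j+1}\big\}\,dm_*\geq b_j\lfloor\log_2j\rfloor .
$$
These lower bounds are not summable, so the series diverges a.e.\ by
Kolmogorov's three-series theorem.
\qed

\begin{proposition}\label{prop:rate}
Let $\alpha>0$, and let $(\eta_n)$ be positive numbers decreasing to $0$.
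There is an $f\geq0$ on $\mathbb Z_+$ with
$\int f\log^\alpha(e+f)\,d\nu<\infty$ such that, at every point,
$$
\limsup_{n\to\infty}\frac{n^\alpha}{\eta_n}\Big|Q^nf-\int f\,d\nu\Big|=\infty .
$$
\end{proposition}

\noindent{\sc Proof.}
Choose increasing integers $N_j\geq2$ with $N_{j+1}-N_j\to\infty$ and
$\eta_{N_j-1}\leq j^{-3}$. Let $b_j=j^{-2}N_j^{-\alpha}$ and
$f=\sum_jb_je_{N_j}$. The integrability condition holds because
$\sum_jb_jN_j^\alpha<\infty$. Fix $k\in\mathbb Z_+$. For large $j$, there is
an $n\in\{N_j-1,N_j\}$ such that $k+n$ is not one of the $N_i$. For this $n$,
\eqref{eq:spike} gives
$$
\int f\,d\nu-Q^nf(k)=\sum_{i:\,N_i\geq n}b_i\geq b_j ,
$$
and $n^\alpha b_j/\eta_n\geq2^{-\alpha}j$.
\qed

\medskip

The last example shows that Theorem~\ref{thm:main} depends on the operators
being iterates, and not only on the decay of their norms.

\begin{proposition}\label{prop:family}
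There are Markov operators $A_n$, $n\geq2$, on $(X_*,m_*)$, with $L^2$ norm
at most $2^{-n/2}$ on mean-zero functions, and an integrable $f\geq0$, such
that $\sup_nA_nf=\infty$ a.e.
\end{proposition}

\noindent{\sc Proof.}
For $2^{i-1}<n\leq2^i$, let $A_n$ be $P_*^{2^i}$ followed by the exchange of
the coordinates $x_i$ and $x_n$. The norm bound is clear. Let
$f(x)=\sum_{i\geq1}i^{-2}e_{2^i+i}(x_i)$. By~\eqref{eq:spike},
$$
A_nf(x)\geq i^{-2}2^{i+1}\ind_{\{x_n=i\}},\qquad2^{i-1}<n\leq2^i .
$$
The events on the right are independent as $n$ varies, and for each $i$ their
probabilities add up to $1/4$. So almost surely infinitely many of them
occur.
\qed

\section{Almost uniform convergence in noncommutative $L^1$}\label{sec:nc}

Let $\clM$ be a von Neumann algebra with a faithful normal tracial state
$\tau$. Let $T:\clM\to\clM$ be a normal, positive, unital linear map with
$\tau\circ T=\tau$. It extends to a contraction of each $L^p(\clM)$;
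see~\cite{junge-xu}. A sequence $x_n$ converges to $x$ {\em almost uniformly}
if, for every $\varepsilon>0$, there is a projection $e\in\clM$ with
$\tau(1-e)\leq\varepsilon$ and $\|(x_n-x)e\|\to0$. The weaker bilateral
notion has $e(x_n-x)e$ in place of $(x_n-x)e$.

Yeadon~\cite{yeadon} proved bilateral convergence of ergodic averages in
$L^1(\clM)$, and Junge and Xu~\cite{junge-xu} extended Stein's theorem to
$L^p(\clM)$ for $p>1$. Hong and Ricard~\cite{hong-ricard} showed that
one-sided convergence of ergodic averages can fail for $1\leq p<2$. For
ergodic maps with a spectral gap it holds down to $p=1$, and for the iterates
themselves.

\begin{theorem}\label{thm:nc}
Suppose $\clM\neq\mathbb C$ and
$\kappa:=\sum_{n\geq0}\|T^n-\tau(\cdot)1\|_{L^2\to L^2}<\infty$. Then
$T^nx\to\tau(x)1$ almost uniformly for every $x\in L^1(\clM)$. Moreover, for
every $\lambda>0$ there is a projection $e$ such that
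$$
\tau(1-e)\leq\frac{C\kappa}{\lambda}\|x\|_1
\qquad\mbox{and}\qquad\sup_n\|(T^nx)e\|\leq\lambda,
$$
where $C$ is an absolute constant.
\end{theorem}

\noindent{\sc Proof.}
Writing $x$ as a combination of four positive elements and intersecting the
corresponding projections, we may assume $x\geq0$ and $x\neq0$. Starting from
$r_0=x$, define $g_n$, $h_n$ and $r_{n+1}=Th_n$ as in~\eqref{eq:scheme},
using the functional calculus of $r_n$. Let $p_n=\ind_{(\theta,\infty)}(r_n)$,
so that $h_n=h_np_n$ and $\theta p_n\leq g_n$. Let
$w_n=\sum_{k\leq n}\big(T^{n-k}g_k-\tau(g_k)1\big)$. Since
$g_k^2\leq\theta g_k$, the proof of Proposition~\ref{prop:key} gives
$0\leq h_n\leq T^nx$ and
\begin{gather}
T^nx=h_n+\big(\tau(x)-\tau(h_n)\big)1+w_n,\label{eq:ncdecomp}\\
\sum_n\tau(p_n)\leq\frac{\tau(x)}{\theta},\qquad
\sum_n\|w_n\|_2^2\leq\kappa^2\theta\,\tau(x).\nonumber
\end{gather}
As before,
$$
\tau(h_n)\leq\tau(p_nT^nx)\leq\|T^nx-\tau(x)1\|_1+\tau(x)\tau(p_n)\to0 .
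$$
The projection $e_0=\bigwedge_n(1-p_n)$ satisfies
$\tau(1-e_0)\leq\tau(x)/\theta$ and $h_ne_0=0$ for all $n$.

We first prove the maximal inequality. If $\tau(x)>\lambda/2$ we may take
$e=0$. Otherwise, let $\theta=\lambda/(2\kappa)$, $W=\sum_nw_n^*w_n$ and
$e=e_0\wedge\ind_{[0,\lambda^2/4]}(W)$. Then
$\tau(1-e)\leq4\kappa\tau(x)/\lambda$ and
$\|w_ne\|^2\leq\|eWe\|\leq\lambda^2/4$. So~\eqref{eq:ncdecomp} gives
$\|(T^nx)e\|\leq\lambda$.

For the convergence, given $\varepsilon>0$ let $\theta=2\tau(x)/\varepsilon$.
Choose positive numbers $c_n\to\infty$ such that $W'=\sum_nc_n^2w_n^*w_n$ has
finite trace, and then choose $K$ with
$\tau(\ind_{(K,\infty)}(W'))\leq\varepsilon/2$. For
$e=e_0\wedge\ind_{[0,K]}(W')$ we have $\tau(1-e)\leq\varepsilon$ and
$$
\big\|\big(T^nx-\tau(x)1\big)e\big\|\leq\tau(h_n)+\frac{\sqrt K}{c_n}\to0,
$$
as required.
\qed

\section*{Statement on the use of AI}
This paper, including its proofs, was written by an AI system.

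\end{document}
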